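\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nub}{\nu_\bullet}
\newcommand{\nuw}{\nu_\circ}
\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}
\newcommand{\bor}{\mathfrak b}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Voronoi cells in Ising clusters: arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random map of fixed size and genus, coupled with the Ising model at any temperature and in any magnetic field. Pick $k$ points in one spin cluster, and split this cluster into Voronoi cells for its own graph distance. We prove that the vector of cell volumes is exactly uniform among the compositions of the volume of the cluster. The same holds for Potts and Fortuin--Kasteleyn clusters.

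This follows from an identity for hypermaps of any genus, with arbitrary weights on the faces of both colors: the generating function of Voronoi cells is a divided difference of the generating function of rooted hypermaps. The proof encodes geodesics by a random block Hessenberg matrix and applies a Toda flow to it. We also deduce that Voronoi masses are uniform on the simplex in the stable carpets and gaskets. Thus the law conjectured by Chapuy for Brownian surfaces holds far outside their universality class.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\emph{Combinatorial maps} are graphs drawn on surfaces. Their enumeration in arbitrary genus is governed by the \emph{KP hierarchy}. Goulden and Jackson~\cite{GJ} showed that the generating function of bipartite maps solves these equations, and deduced a quadratic recursion for triangulations. Bousquet-M\'elou, Carrance and Louf~\cite{BCL} extended this method to maps \emph{with matter}. They turned the first KP equation into a PDE for the Ising model on cubic maps, with a view to the geometry of these maps in high genus. As they point out, it is poorly understood what such equations say about the maps themselves. The published bijective explanations deal mostly with one-face maps and planar maps~\cite{CFF,Louf}.

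Chapuy~\cite{Chapuy} discovered that the answer involves \emph{Voronoi cells}. Two random points split the Brownian surface of genus $g$ into two cells, of masses $X$ and $1-X$. He showed that the large-size limit of the Goulden--Jackson recursion is equivalent to the identity $\mathbb E[X(1-X)]=1/6$ for all $g$. He conjectured that, for $k$ points, the vector of masses is uniform on the simplex. The analogous statement for continuum one-face maps is proved in~\cite{AACFG}. A calculation of Guitter~\cite{Guitter} supports the conjecture for two points on the sphere, and Sun~\cite{Sun} represents the planar volumes by integrals over schemes.

All these works concern maps without matter, and matter changes the geometry. For instance, the spin clusters of critical Ising triangulations are maps with large faces~\cite{AM}, and the scaling limits of maps with large faces are not Brownian~\cite{LGM,CMR}. Our main result is that the uniform law nevertheless holds in Ising clusters. It holds exactly, in every size and genus and at every temperature.

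\medskip
An \emph{Ising map} is a map, with arbitrary degrees, whose vertices are colored black or white. Its weight is $\nub^{\mathrm e^\bullet}\nuw^{\mathrm e^\circ}c^{\mathrm v^\bullet}$, where $\mathrm e^\bullet$ and $\mathrm e^\circ$ count monochromatic black and white edges, and $\mathrm v^\bullet$ counts black vertices. A \emph{cluster} is a connected component of the graph formed by all vertices and the monochromatic edges. Its \emph{volume} is the number of half-edges of the map, monochromatic or not, that are incident to its vertices.

We mark points by inserting in the corners $k$ numbered dangling half-edges, called \emph{legs}. A corner may receive several legs, and legs do not count in volumes. Suppose that all legs are attached to one cluster $C$, and label each vertex of $C$ by its distance, in $C$, to the set of vertices carrying a leg. A half-edge is \emph{descending} if it is a leg, or if it leads along an edge of $C$ to a smaller label. Each half-edge $h$ incident to $C$ is assigned to a \emph{cell} by the following rule.
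\begin{quote}
Turn counterclockwise around the vertex, starting with $h$ itself, until a descending half-edge is met. If it is the $i$th leg, then $h$ lies in cell $i$. Otherwise, cross this edge and start again from the opposite half-edge.
\end{quote}
This path is a geodesic to a nearest leg, so the rule only serves to break ties. A \emph{$k$-composition} of $m$ is a $k$-tuple of nonnegative integers with sum $m$.

\begin{theorem}\label{thm:ising}
Fix $g\ge0$, $n,k\ge1$ and $\nub,\nuw,c>0$. Among the Ising maps of genus $g$ with $n$ edges and $k$ legs attached to a common cluster $C$, draw one with probability proportional to its weight. Conditionally on $C$ having volume $m$, the vector of the numbers of half-edges in the $k$ cells is uniform among the $k$-compositions of $m$.

The same holds for the spin clusters of the Potts model, and for the open clusters of the Fortuin--Kasteleyn model with any parameters $0<p<1$ and $q>0$.
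\end{theorem}

The statement is not true map by map. Take $k=2$ and the two planar maps with $2$ edges and $2$ vertices, with all vertices black. The numbers of ways to insert the legs, up to isomorphism, are as follows.
\[
\begin{array}{l|ccccc}
\text{volume of cell }1&0&1&2&3&4\\ \hline
\text{double edge}&1&0&3&0&1\\
\text{loop and pendant edge}&4&5&2&5&4
\end{array}
\]
Only the sum of the two rows is constant. For $\nub=\nuw=\nu\neq1$ and $c=1$, these two maps have different partition functions, $2(\nu^2+1)$ and $2\nu(\nu+1)$. Hence the theorem would be false for the graph distance of the whole map.

Our second result deals with \emph{hypermaps}, the duals of the bipartite maps counted by the series of~\cite{GJ,BCL}. Their edges are naturally oriented, and their Voronoi cells are defined with oriented paths (Section~\ref{sec:def}). A \emph{monogon} is a black face of degree~$1$.

\begin{theorem}\label{thm:hyper}
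Fix the genus and the degrees of all black and white faces, with $k+r$ monogons. Draw uniformly a hypermap with these data and with $k$ distinct numbered monogons, called sources. Then the vector of the numbers of other monogons in the $k$ cells is uniform among the $k$-compositions of $r$.
\end{theorem}

This applies to the Ising cubic maps of~\cite{BCL}: to their clusters at any temperature, and to the whole map in the antiferromagnetic regime (Section~\ref{sec:cubic}). It also gives a meaning to the relative weight of the two terms $\frac1{12}H_{1,1,1,1}$ and $\frac12H_{1,1}^2$ in the KP equation (Remark~\ref{rem:KP}).

Our third result concerns the \emph{stable carpets and gaskets} $\mathcal S_\alpha$, $1<\alpha<2$, of Curien, Miermont and Riera~\cite{CMR}. These are the scaling limits of planar bipartite maps with large faces. They have Hausdorff dimension $2\alpha$ and are not surfaces.

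\begin{theorem}\label{thm:stable}
For every $\alpha\in(1,2)$ and $k\ge2$, the masses of the Voronoi cells of $k$ independent uniform points of $\mathcal S_\alpha$ are uniformly distributed on the simplex.
\end{theorem}

The same proof covers the case without matter, that is, Chapuy's conjecture for orientable Brownian surfaces. We do not establish a scaling limit for the Ising clusters themselves, and our proofs are not bijective.

\medskip
Our approach is to write the generating function of Voronoi cells as a cumulant of resolvents of a random block matrix. The blocks are indexed by the distance to the sources, and each cell has its own spectral parameter. We then integrate by parts along a vector field of the Toda hierarchy, which replaces a resolvent by its divided difference.

Several ingredients are classical. Oriented distances in hypermaps come from~\cite{BDG}, and the description of Voronoi cells by labeled maps from~\cite{Miermont}. The Toda vector fields are those of~\cite{UT}, and the invariance of Gibbs measures under Toda flows is a familiar idea~\cite{Spohn}. The closest result that we know is a theorem of Nakano, Trinh and Trinh~\cite{NTT}: the spectral measure of a certain scalar Jacobi matrix with independent entries is a Dirichlet process. It corresponds to our model with $1\times1$ blocks and black faces of degree $2$, a case that sees neither the genus nor the matter.

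The paper is organized as follows. Section~\ref{sec:hyper} states the main identity and encodes hypermaps by forests. Section~\ref{sec:matrix} proves the identity. In Section~\ref{sec:special} we expand it in two ways, one of which gives Theorem~\ref{thm:hyper}. Section~\ref{sec:ising} is devoted to the Ising model, and Section~\ref{sec:limits} to bipartite maps and scaling limits.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hypermaps with sources}\label{sec:hyper}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Definitions}\label{sec:def}

Maps are connected unless stated otherwise. They lie on closed oriented surfaces and are taken up to isomorphism. A \emph{hypermap} is a map whose faces are black or white, each edge separating two faces of different colors. We orient every edge so that its black face is on its left.

Let $\beta(e)$ and $\omega(e)$ be the edges that follow $e$ along its black face and along its white face. Then $\rho:=\omega\beta^{-1}$ sends an edge to the next outgoing edge, counterclockwise around its tail. Conversely, any two permutations $\beta,\rho$ of a finite set define a possibly disconnected hypermap. Its vertices are the cycles of $\rho$, and the head of $e$ is the tail of $\beta(e)$. We identify a monogon with its edge, which is a fixed point of $\beta$.

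Let $s_1,\dots,s_k$ be distinct monogons, called \emph{sources}. A hypermap with at least one source has no nontrivial automorphism. The \emph{level} of a vertex is the length of a shortest oriented path that reaches it from a vertex carrying a source. Such a path exists, because every edge lies on an oriented cycle. The level $\ell(e)$ of an edge is that of its tail. An edge is \emph{geodesic} if it is a source, or if the level of its head exceeds that of its tail. Every vertex is the head of a geodesic edge.

The \emph{parent} of an edge $f$ is the first geodesic edge entering its tail that one meets when turning counterclockwise from $f$. In other words, it is $\beta^{-1}\rho^j(f)$ for the least $j\ge0$ that makes this edge geodesic. A source is its own parent. Starting from $f$ and taking parents repeatedly, we follow a geodesic backwards and end at a source $s_i$. We then say that $f$ lies in \emph{cell} $i$, and write $i(f)=i$.

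\subsection{The main identity}

Fix an integer $N\ge1$ and indeterminates $u$, $q_1,q_2,\dots$, $\lambda_1,\dots,\lambda_N$. For $k\ge1$, define
\begin{equation}\label{eq:Fk}
F_k(x_1,\dots,x_k)=\sum_{\h}u^{\mathrm v(\h)}\prod_{b}q_{\deg b}\prod_{w}\left(\sum_{a=1}^N\prod_{f\in w}\frac1{\lambda_a-x_{i(f)}}\right).
\end{equation}
The sum runs over hypermaps $\h$ of any genus with $k$ sources, and $\mathrm v(\h)$ is the number of vertices. The products run over the black faces $b$ other than the sources, the white faces $w$, and the edges $f$ of $w$. The hypermaps with $n$ edges contribute a rational function that is homogeneous of degree $-n$ in the $\lambda_a$ and $x_i$. All identities between such series are understood degree by degree.

The \emph{divided difference} of a function $F$ is
\[
F[x_1,\dots,x_k]=\sum_{i=1}^k\frac{F(x_i)}{\prod_{j\ne i}(x_i-x_j)}.
\]

\begin{theorem}\label{thm:main}
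For all $k\ge1$, we have $F_k(x_1,\dots,x_k)=(k-1)!\,F_1[x_1,\dots,x_k]$.
\end{theorem}

\subsection{From hypermaps to forests}

Consider $k$ rooted plane trees. A node is \emph{inner} if it is a root or has a child, and is a \emph{leaf} otherwise. Roots have depth $0$. The level $\ell(f)$ of a non-root node is its depth minus one.

The \emph{run} of a leaf $f$ is the longest sequence $(e_1,\dots,e_r,f)$ of non-root nodes in which each term but the first is the last child of the previous one. We write $\ell^-(f)=\ell(f)-r$ for the level of its first term. The runs partition the non-root nodes.

A \emph{glued forest} consists of $k$ such trees and a permutation $\theta$ of their nodes such that:
\begin{itemize}
\item if $e$ is inner, then $\theta(e)$ is inner and has the same depth;
\item if $f$ is a leaf, then $\theta(f)$ is a leaf and $\ell^-(\theta(f))\le\ell(f)$.
\end{itemize}
Let $\gamma$ be the permutation that sends each node to the next one in the depth-first order of its tree, read cyclically.

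\begin{lemma}\label{lem:forest}
Glued forests are in bijection with possibly disconnected hypermaps with $k$ sources in which each component contains a source. The nodes of the $i$th tree are the edges of cell $i$. The vertices correspond to the cycles of $\theta$ on inner nodes, and their level is the depth of these nodes. The black faces other than the sources correspond to the cycles of $\theta$ on leaves, and their degree is the total length of the runs of these leaves. Finally, $\omega=\gamma\theta$.
\end{lemma}

\begin{proof}
Start from a hypermap. The edges with parent $e$ are consecutive for $\rho$, and the last one is $\beta(e)$. We call this sequence the \emph{list} of $e$. These lists define $k$ plane trees rooted at the sources, once each source is removed from the end of its own list. The inner nodes are the geodesic edges.

For $e$ geodesic, let $\theta(e)$ be the next geodesic edge entering the head of $e$, counterclockwise. For $f$ not geodesic, let $\theta(f)$ be the next non-geodesic edge along its black face. Then $\beta(f)$ is the first term of the run of $\theta(f)$. Since the level does not increase along $f$, we get $\ell^-(\theta(f))\le\ell(f)$. We thus obtain a glued forest, from which the hypermap is recovered as follows:
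\begin{itemize}
\item the cycles of $\rho$ are obtained by concatenating the lists along the cycles of $\theta$ on inner nodes;
\item $\beta$ fixes the roots, and its other cycles are obtained by concatenating the runs along the cycles of $\theta$ on leaves.
\end{itemize}

Conversely, take any glued forest, append each root to its own list of children, and define $\rho$ and $\beta$ by these two rules. Label each vertex by the common depth of the corresponding inner nodes. The label increases by $1$ along a non-root inner node, and does not increase along a leaf. The vertices with label $0$ are those that carry a root, and every other vertex is the head of a non-root inner node. Hence the labels are the levels, and the inner nodes are the geodesic edges. Their images by $\beta$ are exactly the last terms of the lists, so the parents in the hypermap are those of the forest. The two constructions are therefore inverse to each other.

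It remains to compute $\omega=\rho\beta$. If $e$ is inner, then $\beta(e)$ ends the list of $e$. So $\rho\beta(e)$ begins the list of $\theta(e)$, and equals $\gamma\theta(e)$. If $f$ is a leaf, then $\beta(f)$ begins the run of $\theta(f)$. So $\rho\beta(f)$ is the next term in the list containing $\beta(f)$, which is again $\gamma\theta(f)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A matrix model and a Toda flow}\label{sec:matrix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Each homogeneous part of $F_k$ is a polynomial in $u$. To prove Theorem~\ref{thm:main}, we may thus assume that $u$ is a positive integer.

\subsection{From forests to matrices}

Fix a large integer $L$. For $0\le j\le i\le L$, let $Q_{ij}$ be an $N\times N$ matrix. For $0\le\ell\le L$, let $X_\ell$ be an $N\times u$ matrix. All their entries are independent standard complex Gaussian variables. We set $W_\ell=X_\ell X_\ell^*$, and $P_{ji}=Q_{ij}^*$ for $j\le i$. We complete these into two block matrices $Q$ and $P$, indexed by $\{0,\dots,L\}$, by setting
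\[
Q_{\ell-1,\ell}=W_\ell,\qquad P_{\ell,\ell-1}=\mathrm{Id}\qquad(1\le\ell\le L),
\]
all other blocks being zero. The Gaussian density is then proportional to $\exp(-\tr PQ-\tr W_0)$.

For a polynomial $G$ in the Gaussian variables and their conjugates, we define
\[
\av G=\mathbb E\Bigg[G\,\exp\Bigg(\sum_{d\ge1}\frac{q_d}{d}\tr P^d\Bigg)\Bigg],
\]
the exponential being expanded formally. Each monomial of $\tr P^d$ contains at least $d/(L+1)$ Gaussian entries of $P$, and Wick's formula must pair them with entries of $Q$ in $G$. Hence $\av G$ is a polynomial in the $q_d$, and $\av1=1$. We write $\kappa$ for the joint cumulants associated with $\av\cdot$.

Let $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_N)$. We also write $\Lambda$ for the block diagonal matrix with $L+1$ copies of this block. Set
\[
A=\Lambda-Q,\qquad R(x)=(A-x)^{-1},\qquad M(x)=\tr\big(W_0R(x)_{00}\big),
\]
where $R(x)$ is expanded in powers of $Q$.

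\begin{prop}\label{prop:wick}
The cumulant $\kappa(M(x_1),\dots,M(x_k))$ is the sum~\eqref{eq:Fk}, restricted to the hypermaps in which all vertices have level at most $L$.
\end{prop}

\begin{proof}
With $D=(\Lambda-x)^{-1}$, we have
\[
M(x)=\sum\tr\big(W_0\,D\,Q_{\ell_1\ell_2}\,D\cdots Q_{\ell_m\ell_{m+1}}\,D\big).
\]
The sum runs over $m\ge0$ and over the sequences in $\{0,\dots,L\}$ with $\ell_1=\ell_{m+1}=0$ and $\ell_{j+1}\le\ell_j+1$. Such a sequence $(\ell_1,\dots,\ell_m)$ lists, in depth-first order, the levels of the non-root nodes of a unique plane tree. In the corresponding term, an inner node of depth $\ell$ carries the matrix $W_\ell$, and a leaf $f$ carries $Q_{\ell(f),\ell^-(f)}$. Each of these matrices is cyclically preceded by a factor $D$. So $\prod_iM(x_i)$ is a sum over $k$-tuples of trees, to which we apply Wick's formula.

\emph{Inner nodes.} Pairing the factor $X_\ell$ of a node $e$ with the factor $X_\ell^*$ of a node $\theta(e)$ defines a depth-preserving permutation $\theta$ of the inner nodes. Summing over the column indices of the $X_\ell$ gives a weight $u$ per cycle.

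\emph{Leaves.} A leaf $f$ is paired with a block $P_{\ell^-(f),\ell(f)}$ in some $\tr P^d$. This trace is a sum over closed walks of length $d$, whose steps are either $-1$, carrying the identity, or nonnegative, carrying a Gaussian block. Each trace thus arranges some leaves in a cycle of a permutation $\theta$. A given cycle comes from a walk if and only if $\ell^-(\theta(f))\le\ell(f)$ for all its leaves $f$. The walk is then unique up to its starting point. Its number of steps $-1$ is $\sum_f(\ell(f)-\ell^-(f))$, so $d$ is the total length of the runs. The choices of the starting points and of the order of the traces cancel the factors $1/d$ and the factorials of the exponential. The cycle therefore has weight $q_d$.

\emph{Matrix indices.} In both cases, the pairing identifies the row index of the matrix carried by a node $f$ with the column index of the matrix carried by $\theta(f)$. As $D$ is diagonal, the latter is the row index at $\gamma\theta(f)$. Hence row indices are constant along the cycles of $\gamma\theta$, and are otherwise free. A node of the $i$th tree with row index $a$ receives the weight $1/(\lambda_a-x_i)$.

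By Lemma~\ref{lem:forest}, $\av{\prod_iM(x_i)}$ is the sum of the weights in~\eqref{eq:Fk} over possibly disconnected hypermaps with a source in each component and levels at most $L$. These weights are multiplicative over components, so the cumulant retains the connected ones.
\end{proof}

\subsection{Integration by parts}

The following identity is the heart of the proof.

\begin{prop}\label{prop:flow}
Let $z$ be a new variable. There is a derivation $\delta$ such that
\begin{equation}\label{eq:deltaM}
\delta M(x)=\frac{M(x)-M(z)}{x-z}
\end{equation}
and such that, for every polynomial $G$,
\begin{equation}\label{eq:ibp}
\av{\delta G}=\big\langle\big(M(z)-u\tr R(z)_{LL}\big)\,G\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
We regard the Gaussian variables and their conjugates as independent variables. For any vector field $\delta$ that is polynomial in each degree, Gaussian integration by parts reads
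\begin{equation}\label{eq:gauss}
\av{\delta G}=-\av{(\delta S+\dv\delta)\,G},\qquad S=-\tr PQ-\tr W_0+\sum_d\frac{q_d}d\tr P^d .
\end{equation}

\emph{The vector field.} Let $\bor$ be the space of block lower triangular matrices, diagonal blocks included. Write any block matrix as $E=E_-+E_+$, with $E_-\in\bor$ and $E_+$ strictly block upper triangular. For $\Xi\in\bor$, define a vector field $\delta_\Xi$ by
\[
\delta_\Xi Q_{ij}=[\Xi,A]_{ij}\quad(j\le i),\qquad
\delta_\Xi X_\ell=-\Xi_{\ell-1,\ell-1}X_\ell,\qquad
\delta_\Xi X^*_\ell=X^*_\ell\,\Xi_{\ell\ell},
\]
with $\Xi_{-1,-1}=0$. For $\ell\ge1$, this gives $\delta_\Xi W_\ell=W_\ell\Xi_{\ell\ell}-\Xi_{\ell-1,\ell-1}W_\ell=[\Xi,A]_{\ell-1,\ell}$. The blocks of $[\Xi,A]$ above the superdiagonal vanish. Hence $\delta_\Xi Q=[\Xi,A]$ for the whole matrix, and
\begin{equation}\label{eq:conj}
\delta_\Xi A=[A,\Xi],\qquad\delta_\Xi R(x)=[R(x),\Xi],\qquad\delta_\Xi W_0=W_0\,\Xi_{00}.
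\end{equation}

Now write $R=R(z)$. We let $\delta$ act on the $Q_{ij}$, $X_\ell$ and $X_\ell^*$ as $\delta_\Xi$ with $\Xi=R_-$, and on $P$ by $\delta P=[R_+,P]$. The last matrix is block upper triangular, so this is compatible with $P_{\ell,\ell-1}=\mathrm{Id}$. Since $A$ commutes with $R$, we also have $\delta A=[R_+,A]$.

\emph{Action on $M$.} We have $(\Xi R(x))_{00}=\Xi_{00}R(x)_{00}$ for $\Xi\in\bor$. Hence~\eqref{eq:conj} gives
\[
\delta\big(W_0R(x)_{00}\big)=W_0\big(R(x)R_-\big)_{00}=W_0\big(R(x)R(z)\big)_{00},
\]
because $R_-$ and $R$ have the same block column of index $0$. The resolvent identity yields~\eqref{eq:deltaM}.

\emph{Action on $S$.} The field acts on $P$ and $A$ by the same commutator, so it annihilates $\tr P^d$ and $\tr PA$. Moreover,
\[
\delta\tr(P\Lambda)=\sum_{\ell=0}^L\tr\big(\Lambda(R_{\ell,\ell+1}-R_{\ell-1,\ell})\big)=0,
\]
where blocks with an index outside $\{0,\dots,L\}$ are zero. As $Q=\Lambda-A$, we get $\delta\tr PQ=0$. Therefore $\delta S=-\tr(W_0R_{00})=-M(z)$.

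\emph{Divergence.} The matrix $R$ does not depend on $P$, and the map $E\mapsto[R_+,E]$ is nilpotent. So the entries of $P$ contribute nothing. For a constant $\Xi\in\bor$, we have
\[
\dv\delta_\Xi=\Tr_\bor\big(E\mapsto[E,\Xi]\big)+u\sum_{\ell=0}^L\big(\tr\Xi_{\ell\ell}-\tr\Xi_{\ell-1,\ell-1}\big)
=\Tr_\bor\big(E\mapsto[E,\Xi]\big)+u\tr\Xi_{LL},
\]
where $\Tr_\bor$ is the trace of an endomorphism of $\bor$. Since $\Xi=R_-$ is not constant and $\delta_\Xi$ is linear in $\Xi$, the product rule adds the term
\[
\Tr_\bor\big(E\mapsto\delta_E(R_-)\big)=\Tr_\bor\big(E\mapsto[R,E]_-\big)=\Tr_\bor\big(E\mapsto[R_-,E]\big).
\]
The first equality is~\eqref{eq:conj}. The second holds because $E\mapsto[R_+,E]_-$ moves every block strictly closer to the diagonal, and thus has zero trace. The two traces over $\bor$ cancel, and $\dv\delta=u\tr R_{LL}$. Substituting in~\eqref{eq:gauss} gives~\eqref{eq:ibp}.
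\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $M_i=M(x_i)$. Apply~\eqref{eq:ibp} to $G=\exp(\sum_i\varepsilon_iM_i)$, divide by $\av G$, and extract the coefficient of $\varepsilon_1\cdots\varepsilon_k$. This gives
\begin{equation}\label{eq:cum}
\kappa(M(z),M_1,\dots,M_k)-u\,\kappa(\tr R(z)_{LL},M_1,\dots,M_k)=\sum_{i=1}^k\kappa(M_1,\dots,\delta M_i,\dots,M_k).
\end{equation}

We claim that the second cumulant on the left vanishes in degree $-n$ when $n\le L$. It is a sum over connected Wick diagrams, built on one closed walk through level $L$ and $k$ closed walks through level $0$, whose steps are blocks of $Q$. In degree $-n$ these walks have fewer than $L$ steps in total. So for some $\ell\in\{1,\dots,L\}$, no step goes from $\ell-1$ to $\ell$. The walks being closed, none of them crosses this gap in either direction. A closed walk coming from some $\tr P^d$ cannot cross it either, since its upward crossing would be paired with a downward step of $Q$ across the gap. Pairings between the $W_j$ preserve $j$. The diagram is thus disconnected, which proves the claim.

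Letting $L\to\infty$ in~\eqref{eq:cum}, and using~\eqref{eq:deltaM} and Proposition~\ref{prop:wick}, we obtain
\[
F_{k+1}(z,x_1,\dots,x_k)=\sum_{i=1}^k\frac{F_k(x_1,\dots,x_k)-F_k(x_1,\dots,x_{i-1},z,x_{i+1},\dots,x_k)}{x_i-z}.
\]
If the theorem holds for $k$, then each of the $k$ terms equals $(k-1)!\,F_1[z,x_1,\dots,x_k]$. The result follows by induction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two special cases}\label{sec:special}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem~\ref{thm:main} is an identity between rational functions, which we can expand at $x_i=0$ or at $x_i=\infty$. The divided difference of $1/(\lambda-x)$ is $\prod_i1/(\lambda-x_i)$. Expanding this formula in the same two ways, with $t=-1/x$ and $t_i=-1/x_i$, gives
\begin{equation}\label{eq:h}
x^{r+k-1}[x_1,\dots,x_k]=h_r(x_1,\dots,x_k),\qquad
t^{m+1}[x_1,\dots,x_k]=t_1\cdots t_k\,h_m(t_1,\dots,t_k).
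\end{equation}
Here $h_r$ is the sum of all monomials of degree $r$, each with coefficient $1$. This is where the uniform law comes from.

\subsection{Prescribed degrees}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Set $q_1=0$, so that the only monogons in~\eqref{eq:Fk} are the sources. Expand the weight of each edge $f$ as $\sum_jx_{i(f)}^j\lambda_a^{-j-1}$. We interpret the $j$th term as the insertion of $j$ monogons in the white corner that precedes $f$ at its tail. They lie in the cell of $f$, they change no level and no parent, and they increase the degree of the white face by $j$. Every hypermap with sources is obtained exactly once in this way.

Hence $F_k$ counts all hypermaps with $k$ sources, with a weight $u$ per vertex, $q_d$ per black face of degree $d\ge2$, $p_d:=\sum_a\lambda_a^{-d}$ per white face of degree $d$, and $x_i$ per non-source monogon in cell $i$. For $N\ge n$, the power sums $p_1,\dots,p_n$ are algebraically independent. We may therefore extract the coefficient of a monomial in $u$, the $q_d$ and the $p_d$. This fixes all degrees, the number $r$, and the genus. By Theorem~\ref{thm:main} and~\eqref{eq:h}, the coefficient is a multiple of $h_r(x_1,\dots,x_k)$.
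\end{proof}

\begin{remark}\label{rem:KP}
Let $H$ be the generating function of hypermaps with these weights, and let an index $i$ denote a derivative in $q_i$. Up to the exchange of colors, the first KP equation~\cite[Thm.~2.1]{BCL} reads
\[
H_{1,3}-H_{2,2}=\tfrac1{12}H_{1,1,1,1}+\tfrac12H_{1,1}^2 .
\]
Now $F_1(x)$ is $H_1$ taken at $q_1=x$. By Theorem~\ref{thm:main}, the right-hand side equals
\[
\tfrac12\,\partial_{x_1}\partial_{x_2}\big(F_2(x_1,x_2)+F_1(x_1)F_1(x_2)\big)\Big|_{x_1=x_2=q_1}.
\]
So its two terms together count a single family: hypermaps, connected or not, with two unordered sources and one further marked monogon in each cell, every component containing a source.
\end{remark}

\subsection{Hypermaps with stubs}

We now allow the white corners to contain any number of unlabeled dangling half-edges, called \emph{stubs}. A stub belongs to the cell of the next outgoing edge, counterclockwise. The \emph{size} of a cell is its number of non-source edges plus its number of stubs.

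\begin{cor}\label{cor:stubs}
Fix the number of vertices, the degrees of the non-source black faces, the number of white faces, and the multiset of their numbers of stubs. In a uniform hypermap with $k$ sources and these data, the vector of cell sizes is uniform among the $k$-compositions of the total size.
\end{cor}

\begin{proof}
Replace $\lambda_a$ by $-\lambda_a$ and $x_i$ by $-1/t_i$. The weight of an edge $f$ of cell $i$ becomes $\sum_jt_i^{j+1}\lambda_a^j$, and the $j$th term accounts for $j$ stubs in the white corner preceding $f$. So $F_k$ counts hypermaps with stubs. A cell $i$ of size $m_i$ has weight $t_i^{m_i+1}$, and a white face with $j$ stubs has weight $\pi_j:=\sum_a\lambda_a^j$, where $\pi_0=N$.

Theorem~\ref{thm:main} holds for all $N$ and all $\lambda_a$, so we may treat $\pi_0,\pi_1,\dots$ as independent variables. A monomial in $u$, the $q_d$ and the $\pi_j$ fixes the data of the statement, and in particular the total size $m$. Its coefficient in $F_1$ is a multiple of $t^{m+1}$. By~\eqref{eq:h}, its coefficient in $F_k$ is a multiple of $t_1\cdots t_k\,h_m(t_1,\dots,t_k)$.
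\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ising maps}\label{sec:ising}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Clusters of general maps}

We resample a cluster given the rest of the map, as in the gasket decomposition of loop models~\cite{LGM,BBG}. The point to check is that the genus is preserved.

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Let $\m$ be the random Ising map. Let $K$ consist of the vertices and edges of $C$, the legs, and the other half-edges incident to $C$, seen as stubs. With the cyclic orders inherited from $\m$, it is a map on a surface of its own. Number the half-edges of $\m$ uniformly at random. Let $\tau$ be the permutation that sends each stub to the next one along its face of $K$.

We condition on the following data: the color of $C$; the part of $\m$ outside $K$, with its colors and the way it is attached to the stubs; the permutation $\tau$; and the numbers of vertices, edges and faces of $K$.

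Let $K'$ be any connected map with $k$ legs and the same data, and put it in place of $K$. The result is connected, has the same weight as $\m$, and has $K'$ as a cluster. It also has the same number of faces. Indeed, the faces of $K'$ without stubs remain faces, and their number is fixed. The contour of any other face enters $K'$ through some stub $h$ and leaves it through $\tau(h)$, so these faces are determined by $\tau$ and the outside part. By Euler's formula, the genus is unchanged.

Thus $K$ is conditionally uniform among such maps $K'$. The number of ways to number the stubs of a map so as to obtain $\tau$ depends only on the numbers of stubs in its faces. After forgetting the numbering, $K$ is therefore uniform among the maps with $k$ legs and prescribed numbers of vertices, edges, faces, and stubs per face.

Now open each edge of $K$ into a black face of degree $2$, and each leg into a source. This is a bijection onto the hypermaps with stubs whose non-source black faces have degree $2$. Each half-edge of an edge of $K$ becomes an outgoing edge, and the rule of the introduction becomes the parent rule of Section~\ref{sec:def}. Corollary~\ref{cor:stubs} concludes.

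For the Potts model the argument is the same. For the Fortuin--Kasteleyn model, the stubs are the halves of closed edges, and the outside data also record which stubs are joined to each other. The substitution preserves the numbers of open edges, closed edges and clusters, hence the weight.
\end{proof}

The proof shows that the law stays uniform if we also condition on the numbers of vertices and monochromatic edges of each color. Given the volume of $C$, the cell volumes are thus independent of the energy and of the magnetization.

\subsection{Ising cubic maps}\label{sec:cubic}

We turn to the model of~\cite{BCL}, in its dual form. The faces of a triangulation are black or white. An edge has weight $\nub$ if it separates two black faces, $\nuw$ if it separates two white faces, and $1$ otherwise, in which case it is \emph{frustrated}.

Cut the surface along the frustrated edges, so that the black triangles form surfaces with boundary. Replace each of these surfaces by black discs, one per boundary component, glued back along the same edges. Then open each white monochromatic edge into a black face of degree $2$. The result is a disjoint union of hypermaps whose white faces are triangles, which we call the \emph{white components}. In a white component, monochromatic edges can be used in both directions and frustrated edges in one direction. The monogons are the boundary components of length~$1$.

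\begin{cor}\label{cor:cubic}
Let $\nub,\nuw>0$. Draw an Ising triangulation of fixed size and genus, together with $k$ sources in a common white component, with probability proportional to its weight. Given that this component has $r$ other monogons, the vector of their numbers in the $k$ cells is uniform among the $k$-compositions of $r$.
\end{cor}

\begin{proof}
Condition on the black surfaces, on the other components, on the list of boundaries attached to the chosen component $K$, and on its numbers of triangles and vertices. The vertices of the triangulation are those of the white components together with the inner vertices of the black surfaces. So $K$ can be replaced by any connected hypermap with the same data, without changing the genus or the weight.

Hence $K$ is uniform among the hypermaps with given genus and degrees in which some black faces are identified with the given boundaries. The number of such identifications depends only on the degrees. Theorem~\ref{thm:hyper} applies.
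\end{proof}

In the antiferromagnetic regime we can treat the whole map. Assume that $\nub\nuw<1$. Consider Ising triangulations of fixed size and genus with $k+r$ additional black faces of degree $1$, of which $k$ are sources. As in~\cite[Sec.~3.1]{BCL}, replace each edge by a bundle of digons of alternating colors, so as to obtain a hypermap. We take $2j$ digons for a frustrated edge and $2j+1$ for a monochromatic one, where $j\ge0$ is chosen independently for each edge, with probability $(1-\nub\nuw)(\nub\nuw)^j$.

The oriented distance in this hypermap has a simple description. It is the distance in the triangulation after each frustrated edge has been made one-way with probability $1-\nub\nuw$. Moreover, the probability of a hypermap is proportional to $\nub^a\nuw^b$, where $a$ and $b$ count its white and black digons. It is thus uniform given its degrees, and Theorem~\ref{thm:hyper} gives the following result.

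\begin{cor}
For $\nub\nuw<1$, the vector of the numbers of non-source monogons in the $k$ cells of this hypermap is uniform among the $k$-compositions of $r$.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bipartite maps and scaling limits}\label{sec:limits}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Bipartite maps with prescribed face degrees}

Consider a bipartite map with $k$ legs, all attached to the same class of the bipartition. Legs do not count in face degrees. We define cells by the rule of the introduction, applied to the whole map. The labels of adjacent vertices differ by exactly $1$, so both halves of an edge lie in the same cell.

\begin{prop}\label{prop:bip}
Draw uniformly such a map, with prescribed genus and face degrees, and with $n\ge1$ edges. The vector of the numbers of edges in the $k$ cells is uniform among the $k$-compositions of $n$.
\end{prop}

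\begin{proof}
We use a bijection of Bouttier, Fusy and Guitter~\cite[Cor.~1 and Sec.~2.7]{BFG}, which extends those of~\cite{Miermont,AB}. Up to a reflection, it is as follows. Let $B$ be a bipartite map with integer vertex labels that differ by $1$ along each edge. Walk around each face, keeping it on the left, and select the corners that are followed by an increase of the label. Join these corners cyclically to form a black face. Then erase the old edges and the isolated vertices. This is a genus-preserving bijection onto the hypermaps $\h$ with vertex labels that increase by at most $1$ along each oriented edge. A face of degree $2d$ gives a black face of degree $d$.

Orient the edges of $B$ upwards. Each edge $f$ of $B$ follows exactly one selected corner, and thus corresponds to an edge $f'$ of $\h$ with the same tail. The cyclic orders of outgoing edges are the same in both maps. The label increases along $\beta^{-1}(f')$ if and only if the counterclockwise neighbor of $f$ at its tail is an incoming edge $e$. In this case $\beta^{-1}(f')=e'$.

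It follows that $B$ and $\h$ have the same \emph{minima}, that is, vertices that are not entered from a smaller label. In both maps, the labels are the distances from a given set of vertices if and only if this set is the set of minima and all its labels are $0$. We place the sources of $\h$ in the same cyclic positions, among outgoing edges, as the legs of $B$. This gives a bijection between the maps of the statement and the hypermaps with $k$ sources and prescribed genus and black degrees. By the previous paragraph, $f\mapsto f'$ preserves cells. We conclude by Corollary~\ref{cor:stubs} without stubs, summed over the numbers of vertices and white faces.
\end{proof}

\subsection{Passing to the limit}

Let $B_n$ be random rooted bipartite maps whose numbers of edges tend to infinity, and which are uniform given their genus and face degrees. Let $a_n\to\infty$. We consider three conditions.
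\begin{enumerate}
\item[(a)] The vertex set of $B_n$, with the graph distance divided by $a_n$ and the uniform probability measure, converges in law to a space $(\mathcal S,d,\mu)$ for the Gromov--Hausdorff--Prokhorov topology.
\item[(b)] Given $B_n$, a uniform edge and a uniform vertex can be coupled so that their distance is $o(a_n)$ in probability.
\item[(c)] For three independent points $x,y,y'$ of law $\mu$, almost surely $d(x,y)\ne d(x,y')$.
\end{enumerate}

\begin{lemma}\label{lem:limit}
Under these conditions, the masses of the Voronoi cells of $k$ independent points of law $\mu$ are uniformly distributed on the simplex.
\end{lemma}

\begin{proof}
Insert a first leg in the root corner of $B_n$. Then insert $k-1$ further legs, one at a time, in uniform corners of the same class. If $B_n$ has $E$ edges, there are $(E+1)\cdots(E+k-1)$ ways of doing so. Hence Proposition~\ref{prop:bip} applies given the genus and degrees. The proportions $Y_1,\dots,Y_k$ of edges in the cells therefore converge in law to a uniform point of the simplex.

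Given the unrooted map, the root is uniform. So, up to an error that tends to $0$ in total variation, the legs are attached to endpoints of $k$ independent uniform edges. The moment $\mathbb E[Y_{i_1}\cdots Y_{i_m}]$ is the probability that $m$ further independent uniform edges lie in the cells $i_1,\dots,i_m$.

By (a) and (b), the rescaled distances between these $k+m$ edges converge jointly in law to the distances between $k+m$ independent points of $\mathcal S$. An edge always lies in the cell of a nearest leg, and by (c) there are no ties in the limit. Thus the moment converges to the corresponding moment of the Voronoi masses in $\mathcal S$. All variables are bounded, so the moments determine the law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Fix a non-generic critical sequence of face weights of index $\alpha$, as in~\cite{LGM}. Let $B_n$ be the associated Boltzmann planar bipartite map, conditioned to have $n$ vertices. It is uniform given its face degrees. The main theorem of~\cite{CMR} is condition (a), with $\mathcal S=\mathcal S_\alpha$ and $a_n$ a constant multiple of $n^{1/(2\alpha)}$.

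For (b) and (c) we use the standard encoding by mobiles~\cite{BDG}. Point $B_n$ at a uniform vertex $v_*$, and let $E$ be its number of edges. The contour of the mobile is a sequence of vertices $v_0,\dots,v_E=v_0$ that visits all vertices but $v_*$. The edges of $B_n$ can be listed so that the $j$th one is incident to $v_j$, for $0\le j<E$. Let $Z_j$ be the distance from $v_*$ to $v_j$. We need the following known facts.
\begin{itemize}
\item For $i\le j$, the distance between $v_i$ and $v_j$ is at most $Z_i+Z_j-2\min_{i\le l\le j}Z_l+2$.
\item The process $(Z_{\lfloor Et\rfloor}-Z_0)/a_n$, $0\le t\le1$, converges in law, uniformly, to a continuous process. Given an underlying stable excursion, this limit is Gaussian, and its increment between almost any two times has positive variance~\cite{LGM,CMR}.
\item Given the face degrees, the times of last visit to the $n-1$ vertices are the down steps of a uniform \L ukasiewicz path with prescribed steps~\cite{JS}. By the cycle lemma they form, up to a cyclic shift, a uniform $(n-1)$-subset of $\{0,\dots,E\}$.
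\end{itemize}
By the third fact, the time of last visit to a uniform vertex can be coupled with a uniform time so that they differ by $o(E)$ in probability. The first two facts then give (b). By (a) and (b), the difference $d(x,y)-d(x,y')$ is the limit in law of $(Z_i-Z_j)/a_n$, for independent uniform times $i,j$. The second fact shows that this limit is almost surely nonzero, which is (c). Lemma~\ref{lem:limit} concludes.
\end{proof}

\begin{remark}
Lemma~\ref{lem:limit} also applies to uniform bipartite quadrangulations of fixed genus $g$ with $n$ faces, with $a_n=(8n/9)^{1/4}$. Condition (a) is~\cite[Thm.~1.1]{BM}, the limit being the Brownian surface of genus $g$. Conditions (b) and (c) are the two lemmas of~\cite[Sec.~2.3]{Chapuy}. This gives Chapuy's conjecture for all $g$ and $k$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AACFG}
L.~Addario-Berry, O.~Angel, G.~Chapuy, \'E.~Fusy, and C.~Goldschmidt.
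Voronoi tessellations in the CRT and continuum random maps of finite excess.
In \emph{Proceedings of SODA 2018}, pages 933--946.

\bibitem{AM}
M.~Albenque and L.~M\'enard.
Geometric properties of spin clusters in random triangulations coupled with an Ising model.
arXiv:2201.11922, 2022.

\bibitem{AB}
J.~Ambj{\o}rn and T.~G. Budd.
Trees and spatial topology change in causal dynamical triangulations.
\emph{J. Phys. A}, 46:315201, 2013.

\bibitem{BM}
J.~Bettinelli and G.~Miermont.
Compact Brownian surfaces II. Orientable surfaces.
arXiv:2212.12511, 2022.

\bibitem{BBG}
G.~Borot, J.~Bouttier, and E.~Guitter.
A recursive approach to the $O(n)$ model on random maps via nested loops.
\emph{J. Phys. A}, 45:045002, 2012.

\bibitem{BCL}
M.~Bousquet-M\'elou, A.~Carrance, and B.~Louf.
The Ising model on cubic maps: arbitrary genus.
arXiv:2504.00768, 2025.

\bibitem{BDG}
J.~Bouttier, P.~Di~Francesco, and E.~Guitter.
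Planar maps as labeled mobiles.
\emph{Electron. J. Combin.}, 11:R69, 2004.

\bibitem{BFG}
J.~Bouttier, \'E.~Fusy, and E.~Guitter.
On the two-point function of general planar maps and hypermaps.
\emph{Ann. Inst. Henri Poincar\'e D}, 1:265--306, 2014. arXiv:1312.0502.

\bibitem{Chapuy}
G.~Chapuy.
On tessellations of random maps and the $t_g$-recurrence.
\emph{Probab. Theory Related Fields}, 174:477--500, 2019. arXiv:1603.07714.

\bibitem{CFF}
G.~Chapuy, V.~F\'eray, and \'E.~Fusy.
A simple model of trees for unicellular maps.
\emph{J. Combin. Theory Ser. A}, 120:2064--2092, 2013.

\bibitem{CMR}
N.~Curien, G.~Miermont, and A.~Riera.
The scaling limit of planar maps with large faces.
arXiv:2501.18566, 2025.

\bibitem{GJ}
I.~P. Goulden and D.~M. Jackson.
The KP hierarchy, branched covers, and triangulations.
\emph{Adv. Math.}, 219:932--951, 2008.

\bibitem{Guitter}
E.~Guitter.
On a conjecture by Chapuy about Vorono\"{\i} cells in large maps.
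\emph{J. Stat. Mech.}, 2017. arXiv:1703.02781.

\bibitem{JS}
S.~Janson and S.~\"O. Stef\'ansson.
Scaling limits of random planar maps with a unique large face.
\emph{Ann. Probab.}, 43:1045--1081, 2015.

\bibitem{LGM}
J.-F. Le~Gall and G.~Miermont.
Scaling limits of random planar maps with large faces.
\emph{Ann. Probab.}, 39:1--69, 2011.

\bibitem{Louf}
B.~Louf.
A new family of bijections for planar maps.
\emph{J. Combin. Theory Ser. A}, 168:374--395, 2019.

\bibitem{Miermont}
G.~Miermont.
Tessellations of random maps of arbitrary genus.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:725--781, 2009.

\bibitem{NTT}
F.~Nakano, H.~D. Trinh, and K.~D. Trinh.
The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes.
arXiv:2601.13674, 2026.

\bibitem{Spohn}
H.~Spohn.
Generalized Gibbs ensembles of the classical Toda chain.
\emph{J. Stat. Phys.}, 180:4--22, 2020.

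\bibitem{Sun}
Z.~Sun.
A marked scheme representation for Voronoi volumes in the Brownian map.
arXiv:2610.34255, 2026.

\bibitem{UT}
K.~Ueno and K.~Takasaki.
Toda lattice hierarchy.
\emph{Adv. Stud. Pure Math.}, 4:1--95, 1984.

\end{thebibliography}

\end{document}
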